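# Exact posterior equations for mixed and incomplete data frames with high-rank interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalized low-rank models describe a table of numerical, binary and count variables through main effects and a matrix of interactions. When the rank is proportional to the size of the table, the interactions cannot be estimated consistently, and the natural benchmark for imputation is the posterior distribution. Existing exact results in this regime rely on rotational symmetry, which is destroyed by mixed data types and by a general pattern of missing entries.

We obtain an exact description that needs no such symmetry. For Gaussian factors, every observation pattern, and log-concave likelihoods of bounded curvature that may differ between entries, we prove that the posterior mean of the Gram matrix of the factors asymptotically solves one explicit matrix equation. The same matrix determines the posterior law of a typical row or column, and hence the predictive law of the missing entries. These results hold at every signal-to-noise ratio, with polynomial error bounds that are uniform in the pattern, after a vanishing perturbation of the model. When the number of observations per row and column is at most a small multiple of the rank, we also solve the equation in polynomial time. This gives an asymptotically Bayes-optimal method for every such pattern.

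## 1 Introduction

Surveys, medical records and abundance tables contain variables of several types. Their missing entries often follow a rigid design, with blocks of questions asked only of some respondents. An analyst wants to impute these entries and to know how uncertain the imputations are.

### 1.1 Main effects and interactions

Robin, Klopp, Josse, Moulines and Tibshirani (2018) model each column of such a table by its own exponential family. The matrix of natural parameters is a sparse combination of dictionary elements plus an interaction matrix of rank $r$. For an $m_1\times m_2$ table sampled almost uniformly at rate $p$, the interactions contribute $r/(p\min(m_1,m_2))$ to their bound on the squared error per entry, up to constants and logarithms.

Work on confidence intervals also concerns regimes where the error tends to zero. This includes Chen et al. (2019) for numerical data, and Huang and Gu (2026) and Ouyang et al. (2026) for generalized factor models.

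If $r$ is a fixed fraction of the dimensions, the error is of constant order for every method. Rates then no longer separate good procedures from poor ones, and an expansion around the true parameter is not available.

### 1.2 Generalized low-rank models of proportional rank

The standard Bayesian model gives the factors independent Gaussian entries (Salakhutdinov and Mnih, 2008). At fixed rank, its asymptotics are known even under inhomogeneous noise (Guionnet et al., 2022).

At proportional rank, Parker et al. (2014) and Kabashima et al. (2016) proposed mean-field equations for a general likelihood. Maillard et al. (2022) argued that these equations omit correlations of leading order. They computed the first corrections in a high-temperature expansion and conjectured that the full series would give exact equations. Finding exact equations is the problem considered here.

Exact results are available for a completely observed, rotationally invariant matrix in homogeneous Gaussian noise, where the Bayes estimator is spectral (Bun et al., 2016; Pourkamali and Macris, 2024). They are also available for measurements by random sensing matrices (Xu et al., 2025). He et al. (2026) study denoising under identically distributed non-Gaussian noise. These settings do not cover an arbitrary fixed pattern or likelihoods that vary across the table.

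### 1.3 Contributions

We describe the model in Section 2. In Section 3 we introduce the equation
$$G^{-1}=I-R(G)+K(G),$$
whose unknown is the joint Gram matrix of the row and column factors. The maps $R$ and $K$ are computed from one generalized linear mixed model per row or column. We also give an algorithm and a condition for its convergence (Theorem 1).

Our main result is Theorem 2 in Section 4. It shows that the posterior mean satisfies the equation and determines the posterior of the rows and columns, for every pattern and every noise level. The proof uses no series expansion. Corollary 1 transfers the result to the prediction of missing entries in the unperturbed model, with unknown sparse main effects. Theorem 3 shows that the algorithm is asymptotically Bayes-optimal under the condition of Theorem 1.

Outside that condition we do not prove that the equation has a unique solution. The main effects are treated as nuisance parameters, and we do not give confidence intervals for them.

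**Notation.** We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms, and $|\cdot|$ for the Euclidean norm. The canonical basis is $(e_j)$, and $\operatorname{sym}A=(A+A^\top)/2$. Relative entropy, total variation and the quadratic Wasserstein distance are denoted by $\mathrm{KL}$, $\mathrm{TV}$ and $\mathcal W_2$. Mutual information is $\mathrm I$ and discrete entropy is $\mathrm H$.

## 2 General model and examples

### 2.1 General model

We call a row or a column a *line*, and number the $n=m_1+m_2$ lines from $1$ to $n$. An entry is then a pair $\{i,j\}$ of distinct lines. Our results allow any collection of such pairs, so they also cover symmetric tables.

Line $j$ carries a factor $w_j\in\mathbb R^r$. Let $W$ be the $n\times r$ matrix with rows $w_j$, and put $G^0=WW^\top/r$. The natural parameter of an entry is
$$X^0_{ij}=\sum_{k=1}^N\alpha_kU^k_{ij}+L^0_{ij},\qquad L^0_{ij}=\frac{\langle w_i,w_j\rangle}{\sqrt r}=\sqrt r\,G^0_{ij}.\tag{1}$$
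Here $U^1,\dots,U^N$ is an arbitrary dictionary of main effects. Except in Corollary 1, $\alpha$ is fixed and known, and we absorb it into the likelihood. Given $W$, the entries $Y_{ij}$ are independent, with positive densities $p_{ij}(\cdot\mid L^0_{ij})$. We write $\ell_{ij}(x)=\log p_{ij}(Y_{ij}\mid x)$.

**H1.** For every entry and every value of $Y_{ij}$, the function $\ell_{ij}$ is twice continuously differentiable and $-\lambda\le\ell_{ij}''\le0$.

**H2.** The entries of $W$ are independent $\mathcal N(0,1)$ variables, and $a^{-1}\le n/r\le a$.

The constants $\lambda>0$ and $a\ge1$ are arbitrary. We study the posterior laws of the vectors
$$x^j=\sqrt r\,G^0e_j\in\mathbb R^n .$$
If $j$ is a column, $x^j$ lists its interactions with all rows, observed or not, together with its similarities to the other columns.

### 2.2 Examples

For an exponential family with cumulant function $g_j$, H1 reads $g_j''\le\lambda$. This covers Gaussian, Bernoulli and binomial variables, and count families with bounded support. Probit and ordinal probit likelihoods satisfy H1 with $\lambda=1$. The Poisson family must be truncated. Offsets, scales and data types may all depend on the entry.

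### 2.3 Missing values

The set $\Omega$ of observed entries is an arbitrary deterministic set, and $Y=(Y_{ij})_{\{i,j\}\in\Omega}$. A random pattern independent of the table is handled by conditioning. Let
$$N_j=\{i:\{i,j\}\in\Omega\},\qquad d=\max_j|N_j|,\qquad \ell_j(x)=\sum_{i\in N_j}\ell_{ij}(x_i).$$

## 3 Estimation procedure

For a positive definite $n\times n$ matrix $G$, let $\mu_j(G)$ be the probability law on $\mathbb R^n$ with density proportional to
$$\exp\Big(-\tfrac12x^\top G^{-1}x+\ell_j(x)+\langle\theta,x\rangle\Big),\tag{2}$$
where $\theta$ is chosen so that the mean is $\sqrt r\,Ge_j$. Exactly one such $\theta$ exists, because this exponential family has full support and an everywhere finite Laplace transform.

Thus $\mu_j(G)$ is the posterior in a mixed model with covariance $G$, tilted to have a prescribed mean. Prescribing the mean corrects for the use of line $j$ in forming $G$. This device is familiar from the adaptive mean-field method of Opper and Winther (2001).

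Let $C_j(G)$ be the covariance of $\mu_j(G)$. Define the $n\times n$ matrices $R(G)$ and $K(G)$ by
$$R(G)e_j=\frac1{\sqrt r}\,\mathbb E_{\mu_j(G)}\nabla\ell_j,\qquad K(G)=\frac1r\sum_{j=1}^nK_j(G),\qquad K_j(G)=G^{-1}-G^{-1}C_j(G)G^{-1}.$$
Our estimating equation is
$$\boxed{\,G^{-1}=I-R(G)+K(G).\,}\tag{3}$$
It involves only $G$, the data and the likelihoods. Its residual is
$$\mathcal E(G)=\big(I-R(G)+K(G)\big)G-I .$$

### 3.1 Projected iteration

Let $\mathcal C=\{G=G^\top:I/2\preceq G\preceq2I\}$. The Frobenius projection $P_{\mathcal C}$ onto this set clips the eigenvalues. Put
$$\Psi(G)=\operatorname{sym}\big(I-R(G)+K(G)-G^{-1}\big).$$
Starting from $G^{[0]}=I$, we iterate
$$G^{[k+1]}=P_{\mathcal C}\big(G^{[k]}-\tau\Psi(G^{[k]})\big),\qquad \tau=\frac1{8(5+\lambda+4\lambda^2)^2}.\tag{4}$$

### 3.2 Convergence of the algorithm

**H3.** We have $\lambda(1+\lambda)^3\,d/r\le c_0$, where $c_0>0$ is a sufficiently small absolute constant.

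**Theorem 1.** *Assume H1 and H3. For every data set and all $G,G'\in\mathcal C$,*
$$\langle\Psi(G)-\Psi(G'),G-G'\rangle\ge\tfrac18\|G-G'\|_F^2.\tag{5}$$
*The map in (4) is a contraction in Frobenius norm with ratio $(1-\tau/8)^{1/2}$. It therefore has a unique fixed point $\hat G$, and (3) has no solution in $\mathcal C$ other than possibly $\hat G$.*

*Proof.* See Appendix A.

For Gaussian data, each step is explicit. In general, a step requires $\theta$ and low-order moments of the laws (2). For $G\in\mathcal C$, their potentials have Hessians between $I/2$ and $(2+\lambda)I$. Moments can therefore be approximated in polynomial time by log-concave sampling (Lovász and Vempala, 2007), and $\theta$ by gradient descent on a well-conditioned convex function. Contraction controls the accumulated error. Hence $\hat G$ is computable to inverse-polynomial accuracy in randomized polynomial time.

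## 4 Statistical guarantees

From now on, $C$ and $c$ denote positive constants depending only on $a$ and $\lambda$.

### 4.1 The posterior for an arbitrary pattern

At a phase transition a posterior can be a mixture of well-separated components, and the mean of a mixture need not satisfy an equation obeyed by each component. We use the standard remedy of adding a vanishing amount of side information.

Let $\eta=n^{-1/11}$. Draw $s$ uniformly from $[0,\eta]$ and an $n\times n$ standard Gaussian matrix $Z$, independently of each other and of the model. Set
$$S=\sqrt{sr}\,G^0+Z,\qquad \mathcal Y=(Y,s,S),\qquad \bar G=\mathbb E[G^0\mid\mathcal Y].$$
The matrix $S$ carries at most $\eta n^2=o(n^2)$ nats of information about $W$. The posterior of $W$ has a positive density, so $\bar G$ is positive definite. Let $\nu_j$ be the law of $x^j$ given $\mathcal Y$.

**Theorem 2.** *Assume H1 and H2. For every pattern $\Omega$,*
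$$\frac1{n^2}\sum_{j=1}^n\mathbb E\,\mathcal W_2^2\big(\nu_j,\mu_j(\bar G)\big)\le Cn^{-1/11},\tag{6}$$
$$\frac1n\,\mathbb E\,\|\mathcal E(\bar G)\|_*\le Cn^{-1/22}.\tag{7}$$

*Proof.* See Appendix B.

Assumption H3 is not needed here. The left side of (6) is a squared error per coordinate. The normalization in (7) is that of the identity matrix, which has nuclear norm $n$.

The theorem does not assume that the posterior concentrates near $G^0$. The posterior of $W$ is in general not log-concave. Nevertheless, a typical line has an approximately log-concave posterior, which can be computed from the data and the point estimate $\bar G$.

The next result concerns the predictive laws of the original model, with no side information and with unknown main effects. Let $\alpha$ have any discrete prior, independent of $W$. Fix numbers $\pi_{ij}\in[0,1]$. For $t\in[0,1]$, observe the entries independently with probabilities $t\pi_{ij}$.

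For a missing entry, let $P_{ij}$ be the law of $Y_{ij}$ given $(\Omega,Y)$ only. Let $\bar G$ be the approximate solution of (3) supplied by Theorem 2 given $(\alpha,\Omega)$, and put
$$\bar P_{ij}=\int p_{ij}(\cdot\mid x_i)\,\mu_j(\bar G)(dx).$$

**Corollary 1.** *Under H1 and H2,*
$$\int_0^1\frac1{n^2}\sum_{i<j}\pi_{ij}\,\mathbb E\Big[\mathbf 1_{\{i,j\}\notin\Omega}\,\mathrm{TV}^2(P_{ij},\bar P_{ij})\Big]dt\le C\Big(n^{-1/11}+\frac{\mathrm H(\alpha)}{n^2}\Big).$$

*Proof.* See Appendix C.

Suppose that $\alpha$ has at most $k$ nonzero coordinates, with values in a grid of size $M$. Then $\mathrm H(\alpha)\le k\log(1+NM)$. If this is $o(n^2)$, Bayes imputation is described by an approximate solution of (3) at all but a vanishing fraction of the sampling rates. We may redraw $(\alpha,s,S)$ from its law given $(\Omega,Y)$ without changing the bound. The solution can therefore be taken to be a randomized function of the data alone.

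### 4.2 Bayes optimality of the algorithm

Let $\nu_j^Y$ be the law of $x^j$ given $Y$ alone.

**Theorem 3.** *Assume H1–H3. There is a sequence $\varepsilon_n\to0$, depending only on $a$ and $\lambda$, such that*
$$\frac1n\,\mathbb E\big\|\hat G-\mathbb E[G^0\mid Y]\big\|_F^2+\frac1{n^2}\sum_{j=1}^n\mathbb E\,\mathcal W_2^2\big(\nu_j^Y,\mu_j(\hat G)\big)\le\varepsilon_n .$$

*Proof.* See Appendix D.

In particular, $\hat L_{ij}=\sqrt r\,\hat G_{ij}$ attains the Bayes risk for total squared error up to $o(n^2)$. No perturbation or averaging appears in this statement.

### 4.3 Examples

**Example 1 (Numerical data).** After subtraction of the offsets, let $Y_{ij}\sim\mathcal N(L^0_{ij},1/\Lambda_{ij})$. Put $\Lambda_{ij}=0$ outside $\Omega$, and $\Lambda_j=\operatorname{diag}(\Lambda_{1j},\dots,\Lambda_{nj})$. Then
$$\mu_j(G)=\mathcal N\big(\sqrt r\,Ge_j,\ (G^{-1}+\Lambda_j)^{-1}\big).$$
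Equation (3) says that $G$ is a stationary point of
$$\mathcal F(G)=\operatorname{tr}G-\log\det G+\frac1r\sum_{j=1}^n\log\det(I+\Lambda_jG)+\frac12\sum_{i,j=1}^n\Lambda_{ij}\Big(\frac{Y_{ij}}{\sqrt r}-G_{ij}\Big)^2 .$$
Similar pattern-dependent log-determinants occur in the empirical Bayes criterion of Xin and Wipf (2014), where they serve as a rank penalty.

**Example 2 (Homogeneous noise).** This is a consistency check and is not used in the proofs. Take a symmetric table with all $\Lambda_{ij}=\lambda$, disregard the diagonal, and write $\gamma=n/r$. Equation (3) relates an eigenvalue $g$ of $G$ to an eigenvalue $y$ of $Y/\sqrt r$ through
$$\lambda(y-g)=1-\frac1g+\frac{\gamma\lambda}{1+\lambda g}.$$
The substitution $z=(1+\lambda g)/\gamma$ gives $y=1/z+\gamma z/\lambda+1/(1-\gamma z)$. This is the cubic satisfied by the limiting Stieltjes transform $\mathfrak m(y)$ of the data. Inside the spectrum, its roots are $\mathfrak m(y)$, its conjugate and one real root. Summing the roots yields
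$$g=y-\frac{2\gamma}{\lambda}\operatorname{Re}\mathfrak m(y),$$
which is the estimator of Bun et al. (2016).

## 5 Conclusion

For Gaussian factors of proportional rank, one closed matrix equation governs the posterior mean of a mixed and incomplete table. That mean in turn determines the posterior of its typical rows and columns. The description holds for every pattern and every noise level, and under H3 it is computable in polynomial time.

The main open question is how to select the Bayes solution of (3) when H3 fails, as it does for tables with many informative observations per latent dimension. Extensions to non-Gaussian factors and to inference on individual main effects also remain open.

## References

Bakry, D., I. Gentil and M. Ledoux (2014). *Analysis and Geometry of Markov Diffusion Operators*. Springer.

Bandeira, A. S. and R. van Handel (2016). Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.* 44, 2479–2506.

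Bun, J., R. Allez, J.-P. Bouchaud and M. Potters (2016). Rotational invariant estimator for general noisy matrices. *IEEE Trans. Inform. Theory* 62.

Chen, Y., J. Fan, C. Ma and Y. Yan (2019). Inference and uncertainty quantification for noisy matrix completion. *Proc. Natl. Acad. Sci.* 116.

Geng, Y. and C. Nair (2014). The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages. *IEEE Trans. Inform. Theory* 60.

Guionnet, A., J. Ko, F. Krzakala and L. Zdeborová (2022). Low-rank matrix estimation with inhomogeneous noise. arXiv:2208.05918.

Guo, D., S. Shamai and S. Verdú (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* 51.

He, Z., Q. Chen, J. Ma, H. Zhang and X. Yuan (2026). Extensive-rank matrix denoising under i.i.d. non-Gaussian noise. arXiv:2611.29179.

Huang, C. and Y. Gu (2026). From good starts to optimal inference: generalized latent factor models with missing data. arXiv:2609.11740.

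Johnson, O. and A. Barron (2004). Fisher information inequalities and the central limit theorem. *Probab. Theory Related Fields* 129.

Kabashima, Y., F. Krzakala, M. Mézard, A. Sakata and L. Zdeborová (2016). Phase transitions and sample complexity in Bayes-optimal matrix factorization. *IEEE Trans. Inform. Theory* 62.

Lovász, L. and S. Vempala (2007). The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* 30.

Maillard, A., F. Krzakala, M. Mézard and L. Zdeborová (2022). Perturbative construction of mean-field equations in extensive-rank matrix factorization and denoising. *J. Stat. Mech.*; arXiv:2110.08775.

Opper, M. and O. Winther (2001). Adaptive and self-averaging Thouless–Anderson–Palmer mean-field theory for probabilistic modeling. *Phys. Rev. E* 64.

Ouyang, J., C. Cui, Y. Chen, K. M. Tan and G. Xu (2026). Inference on generalized latent variable models with high-dimensional responses and covariates. arXiv:2604.27305.

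Parker, J. T., P. Schniter and V. Cevher (2014). Bilinear generalized approximate message passing, Part I. *IEEE Trans. Signal Process.* 62.

Pourkamali, F. and N. Macris (2024). Rectangular rotational invariant estimator for high-rank matrix estimation. arXiv:2403.04615.

Powers, R. T. and E. Størmer (1970). Free states of the canonical anticommutation relations. *Comm. Math. Phys.* 16.

Robin, G., O. Klopp, J. Josse, É. Moulines and R. Tibshirani (2018). Main effects and interactions in mixed and incomplete data frames. arXiv:1806.09734.

Salakhutdinov, R. and A. Mnih (2008). Bayesian probabilistic matrix factorization using Markov chain Monte Carlo. *ICML*.

Xin, B. and D. Wipf (2014). Exploring algorithmic limits of matrix rank minimization under affine constraints. arXiv:1406.2504.

Xu, Y., A. Maillard, L. Zdeborová and F. Krzakala (2025). Fundamental limits of matrix sensing: exact asymptotics, universality, and applications. arXiv:2503.14121.

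---

# Supplementary material

We use the following standard facts.

**(F1)** Let $\mu\propto e^{-V}$ with $\nabla^2V\succeq\Gamma^{-1}\succ0$. Then $\operatorname{Cov}(\mu)\preceq\Gamma$, and the Poincaré, Talagrand and logarithmic Sobolev inequalities hold (Bakry et al., 2014):
$$\operatorname{Var}_\mu f\le\|\Gamma\|\,\mathbb E_\mu|\nabla f|^2,\qquad \mathcal W_2^2(\nu,\mu)\le2\|\Gamma\|\,\mathrm{KL}(\nu\|\mu),\qquad \mathrm{KL}(\nu\|\mu)\le\frac{\|\Gamma\|}2\,\mathbb E_\nu\Big|\nabla\log\frac{d\nu}{d\mu}\Big|^2 .$$

**(F2)** Let $x$ be square integrable and $y_t=\sqrt t\,x+z$, where $z$ is standard Gaussian and independent of $(x,\mathcal D)$. Then (Guo et al., 2005)
$$\mathrm I(x;y_T\mid\mathcal D)=\frac12\int_0^T\mathbb E\big|x-\mathbb E[x\mid\mathcal D,y_t]\big|^2dt .$$

**(F3)** For $A,B\succeq0$ and $D=A^{1/2}-B^{1/2}$, we have $\|D\|_F^2\le\|A-B\|_*$ (Powers and Størmer, 1970). If $B\succeq I/2$, the identity $A-B=A^{1/2}D+DB^{1/2}$ also gives $\|D\|_F\le\sqrt2\,\|A-B\|_F$.

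Assumption H1 gives $\ell_{ij}(x+u)\ge\ell_{ij}(x)+u\ell'_{ij}(x)-\lambda u^2/2$. Exponentiating and integrating over the observation yields the first inequality below. That inequality forces the score to be centered, which then gives the second:
$$\mathbb E_x\,e^{u\ell_{ij}'(x)}\le e^{\lambda u^2/2},\qquad \mathrm{KL}\big(p_{ij}(\cdot\mid x)\,\|\,p_{ij}(\cdot\mid x')\big)\le\frac\lambda2(x-x')^2.\tag{8}$$

## A Proof of Theorem 1

Let $\ell:\mathbb R^k\to\mathbb R$ satisfy $-\lambda I\preceq\nabla^2\ell\preceq0$. Take $b\in\mathbb R^k$ and a $k\times n$ matrix $A$ of rank $k$. Write $\mu(b,A)$ for the exponential tilt with mean $b$ of the measure $e^{\ell}\,\mathcal N(0,AA^\top)$. It is the law of $b+A\xi$, where $\xi$ has the centered density proportional to
$$\exp\big(-|\xi|^2/2+\ell(b+A\xi)+\langle\vartheta,\xi\rangle\big).\tag{9}$$
For rectangular $A$, centering forces $\vartheta$ to be orthogonal to $\ker A$. With $\ell=\ell_j$, we have $\mu_j(G)=\mu(\sqrt r\,Ge_j,G^{1/2})$.

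**Lemma 1.** *Write $\mu=\mu(b,A)$ and $G=AA^\top$.*

(i) *If $\nu$ has mean $b$ and $q$ is any exponential tilt of $\mu$, then $\mathrm{KL}(\nu\|\mu)\le\mathrm{KL}(\nu\|q)$.*

(ii) *If $\|A\|,\|A'\|\le M$, then*
$$\mathcal W_2\big(\mu(b,A),\mu(b',A')\big)\le(1+2\lambda M^2)\big(|b-b'|+\|A-A'\|_F\big).$$

(iii) *The matrix $K=G^{-1}-G^{-1}\operatorname{Cov}(\mu)G^{-1}$ satisfies $\operatorname{Cov}_\mu(\nabla\ell,x)=-KG$ and $0\preceq K\preceq-\mathbb E_\mu\nabla^2\ell$.*

(iv) *For fixed $A$, the map $b\mapsto\mathbb E_{\mu(b,A)}\nabla\ell$ has a negative semidefinite Jacobian.*

*Proof.* See Appendix E.

Let $\Pi_j$ be the coordinate projection on $N_j$. Lemma 1(iii) gives, for every $G\succ0$,
$$0\preceq K_j(G)\preceq\lambda\Pi_j,\qquad\|K(G)\|\le\lambda d/r.\tag{10}$$
In particular, $K_j(G)$ is supported on $N_j\times N_j$.

Fix $G,G'\in\mathcal C$. Put $H=G-G'$, $\rho=d/r$, and
$$\beta_j=\sqrt r\,|\Pi_jHe_j|,\qquad\delta_j=\|\Pi_j(G^{1/2}-G'^{1/2})\|_F .$$
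By (F3), $\sum_j\beta_j^2\le r\|H\|_F^2$ and $\sum_j\delta_j^2\le2d\|H\|_F^2$.

By (9), the marginal of $\mu_j(G)$ on $N_j$ has the form $\mu(b,A)$, where $A$ consists of the rows of $G^{1/2}$ indexed by $N_j$. Lemma 1(ii) gives a coupling $(x,x')$ of the marginals for $G$ and $G'$ with
$$(\mathbb E|x-x'|^2)^{1/2}\le(1+4\lambda)(\beta_j+\delta_j).\tag{11}$$

*The term $K$.* Put $u=\nabla\ell_j(x)$ and $u'=\nabla\ell_j(x')$. By (F1), $\operatorname{Cov}(x)\preceq2I$ and $\operatorname{Cov}(u')\preceq2\lambda^2I$. Any two random vectors satisfy $\|\operatorname{Cov}(v,w)\|_F^2\le\mathbb E|v|^2\,\|\operatorname{Cov}(w)\|$. Hence
$$\|\operatorname{Cov}(u,x)-\operatorname{Cov}(u',x')\|_F\le2\sqrt2\,\lambda\,(\mathbb E|x-x'|^2)^{1/2}.$$
Write $G_{(j)}$ for the $N_j\times N_j$ block of $G$. On this block, $K_j(G)G_{(j)}=-\operatorname{Cov}(u,x)$. Also $\|G_{(j)}^{-1}\|\le2$ and $\|G_{(j)}-G'_{(j)}\|_F\le2\sqrt2\,\delta_j$. With (10) and (11), we obtain an absolute constant $C_1$ such that
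$$\|K_j(G)-K_j(G')\|_F\le C_1\lambda(1+\lambda)(\beta_j+\delta_j).$$
Each matrix position belongs to at most $d$ of the blocks. By Cauchy–Schwarz,
$$\|K(G)-K(G')\|_F\le2C_1\lambda(1+\lambda)(\sqrt\rho+\rho)\|H\|_F.\tag{12}$$

*The term $R$.* Write $R(G)-R(G')=D_1+D_2$. Here $D_1$ results from changing the square root while keeping the prescribed means, and $D_2$ from then changing the means. Lemma 1(ii), used as in (11), gives
$$\|D_1\|_F\le\lambda(1+4\lambda)\sqrt{2\rho}\,\|H\|_F,\qquad\|D_2\|_F\le\lambda(1+4\lambda)\|H\|_F .$$
Lemma 1(iv) gives $\langle D_2,H\rangle\le0$.

*Conclusion.* Under H3, $\lambda(1+\lambda)\sqrt\rho\le\sqrt{c_0}$ and $\lambda(1+\lambda)\rho\le c_0$. For small $c_0$, the bound (12) and the bound on $D_1$ add up to at most $\|H\|_F/8$. The matrix $G'^{-1}-G^{-1}=G^{-1}HG'^{-1}$ has inner product at least $\|H\|_F^2/4$ with $H$, and Frobenius norm at most $4\|H\|_F$.

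This proves (5), and shows that $\Psi$ is $(5+\lambda+4\lambda^2)$-Lipschitz on $\mathcal C$. Therefore
$$\|H-\tau(\Psi(G)-\Psi(G'))\|_F^2\le(1-\tau/4+\tau/8)\|H\|_F^2 .$$
Since $P_{\mathcal C}$ is nonexpansive, the map in (4) is a contraction with the stated ratio. Any solution of (3) in $\mathcal C$ is a fixed point. $\square$

## B Proof of Theorem 2

Given the rest of the table, a line follows a mixture of centered Gaussian laws. The next lemma compares such a mixture with a single Gaussian law. It does not require the mixing law to be concentrated.

**Lemma 2.** *Let $\Sigma\succeq0$ be a random $n\times n$ matrix with $\mathbb E\|\Sigma\|^2\le\kappa^2$, where $\kappa\ge1$, and let $\mathcal D$ be any random variable. Given $(\Sigma,\mathcal D)$, let $x,x_1,x_2,\dots$ be independent with law $\mathcal N(0,\Sigma)$. For $0<\eta\le1$ and independent standard Gaussian vectors $z,z_1,z_2,\dots$, put*
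$$\tilde x=x+\sqrt\eta\,z,\qquad\zeta_k=x_k+\sqrt{\eta/2}\,z_k,\qquad\Sigma_k=\mathbb E[\Sigma\mid\mathcal D,\zeta_1,\dots,\zeta_k].$$
*Then, for every integer $m\ge1$,*
$$\mathbb E\,\mathrm{KL}\big(\operatorname{Law}(\tilde x\mid\mathcal D)\,\big\|\,\mathcal N(0,\Sigma_0+\eta I)\big)\le\frac{21\kappa^2n}{\eta^2m}+\frac{\mathbb E\|\Sigma_{m^2}-\Sigma_0\|_F^2}{4\eta^2}.$$

*Proof.* See Appendix F.

The standard Gaussian matrix bound
$$\mathbb P\big(\|G^0\|^{1/2}>1+\sqrt a+u\big)\le e^{-ru^2/2}\tag{13}$$
shows that every fixed moment of $\|G^0\|$ is bounded.

Fix a line $j$. Let $\Sigma$ be $G^0$ with row and column $j$ set to zero, and let $x$ be $x^j$ with coordinate $j$ set to zero. Split the observations into those involving line $j$, written $(Y_j,S_j)$, and the others, written $(Y',S')$. Put $\mathcal D=(Y',s,S')$.

Since $w_j$ is independent of $\mathcal D$ and the other factors, $x$ has law $\mathcal N(0,\Sigma)$ given $(\Sigma,\mathcal D)$. We use the notation of Lemma 2, with $\eta=n^{-1/11}$ and $m=\lceil\eta^{-3}\rceil$. The variables $\zeta_k$ serve only in the proof.

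**Step 1: stability of the conditional mean.** Let $T$ be an observation that is independent of $(Y',S')$ given $W$, and whose conditional law does not depend on $s$. Write $S'_\eta$ for $S'$ at $s=\eta$. Apply (F2) to $\sqrt r\,\Sigma$, conditionally on $Y'$ and then on $(Y',T)$, and subtract. Since $s$ is uniform on $[0,\eta]$,
$$r\,\mathbb E\big\|\mathbb E[\Sigma\mid\mathcal D,T]-\Sigma_0\big\|_F^2=\frac2\eta\,\mathrm I(T;S'_\eta\mid Y')\le\frac2\eta\,\mathrm I(T;W\mid Y').\tag{14}$$
For any fixed law $Q$, the last information is at most $\mathbb E\,\mathrm{KL}(\operatorname{Law}(T\mid W)\|Q)$.

First take $T=(\zeta_1,\dots,\zeta_{m^2})$. Comparison with pure noise bounds the information by $m^2n/\eta$. Thus
$$\mathbb E\|\Sigma_{m^2}-\Sigma_0\|_F^2\le Cm^2/\eta^2.\tag{15}$$

Next let $T$ consist of $Y_j$ and the version of $S_j$ with $s=\eta$. Take for $Q$ its law when $G^0=I$. By (8), the information is at most $\lambda n/2+\eta n$. The actual $S_j$ can be obtained from this version by rescaling and adding noise. Jensen's inequality and (14) therefore give
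$$\mathbb E\big\|\mathbb E[\Sigma\mid\mathcal Y]-\Sigma_0\big\|_F^2\le C/\eta.\tag{16}$$

**Step 2: comparison with a mixed model.** Lemma 2 and (15) yield
$$\mathbb E\,\mathrm{KL}\big(\operatorname{Law}(\tilde x\mid\mathcal D)\,\|\,\mathcal N(0,\Sigma_0+\eta I)\big)\le C(n\eta+\eta^{-10})\le Cn\eta .$$

Given $\mathcal D$, consider the reference model in which $\tilde x\sim\mathcal N(0,\Sigma_0+\eta I)$ and the $Y_{ij}$, $i\in N_j$, are independent with laws $p_{ij}(\cdot\mid\tilde x_i)$. Its posterior is
$$q\ \propto\ e^{\ell_j}\,\mathcal N(0,\Sigma_0+\eta I).$$
By convexity and (8), the expected divergence between the true and reference laws of $Y_j$ given $(\tilde x,\mathcal D)$ is at most $\lambda\,\mathbb E|x-\tilde x|^2/2=\lambda n\eta/2$. Applying the chain rule to $(\tilde x,Y_j)$ in both orders, we get
$$\mathbb E\,\mathrm{KL}\big(\operatorname{Law}(\tilde x\mid\mathcal D,Y_j)\,\|\,q\big)\le Cn\eta .$$
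Conditioning also on $S_j$ increases the left side by $\mathrm I(\tilde x;S_j\mid\mathcal D,Y_j)\le\mathrm I(W;S_j\mid\mathcal D,Y_j)\le n\eta$. Hence $\tilde\nu=\operatorname{Law}(\tilde x\mid\mathcal Y)$ satisfies
$$\mathbb E\,\mathrm{KL}(\tilde\nu\|q)\le Cn\eta.\tag{17}$$

**Step 3: replacing $\Sigma_0$ by $\bar G$.** The mean of $\tilde\nu$ is exactly $b=\sqrt r(\bar Ge_j-\bar G_{jj}e_j)$. Put $A=(\Sigma_0+\eta I)^{1/2}$. The law $q$ is an exponential tilt of $\mu(b,A)$, so Lemma 1(i) and (F1) give
$$\mathcal W_2^2\big(\tilde\nu,\mu(b,A)\big)\le2\|A\|^2\,\mathrm{KL}(\tilde\nu\|q).\tag{18}$$

The matrix $\bar G-\mathbb E[\Sigma\mid\mathcal Y]$ has rank at most two and operator norm at most $2\|\bar G\|$. By (F3) and (16),
$$\mathbb E\|A-\bar G^{1/2}\|_F^2\le n\eta+C\sqrt{n/\eta}+4\,\mathbb E\|\bar G\|\le Cn\eta.\tag{19}$$

Let $\kappa_0=(2+\sqrt a)^2$. By (13), $\mathbb E(\|G^0\|-\kappa_0)_+\le Ce^{-cn}$. Jensen's and Markov's inequalities show that the event
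$$\mathcal A=\{\|\Sigma_0\|\le\kappa_0+1,\ \|\bar G\|\le\kappa_0+1\}$$
has probability at least $1-Ce^{-cn}$. Combining (17)–(19) with Lemma 1(ii), we obtain
$$\mathbb E\big[\mathbf 1_{\mathcal A}\,\mathcal W_2^2\big(\tilde\nu,\mu(b,\bar G^{1/2})\big)\big]\le Cn\eta .$$

Now translate both laws by $\sqrt r\,\bar G_{jj}e_j$. The second becomes $\mu_j(\bar G)$, because $\ell_j$ does not depend on coordinate $j$. The first becomes the conditional law of
$$x^j+\sqrt\eta\,z-\sqrt r\,(G^0_{jj}-\bar G_{jj})e_j .$$
Its expected squared distance from $\nu_j$ is at most $n\eta+2$, since $r\operatorname{Var}G^0_{jj}=2$.

Finally, $\nu_j$ and $\mu_j(\bar G)$ have the same mean. Their squared distance is thus at most $\operatorname{tr}\operatorname{Cov}(\nu_j)+\operatorname{tr}\bar G$, which has $L^2$ norm at most $Cn$. The complement of $\mathcal A$ therefore contributes at most $Cne^{-cn}$. We conclude that $\mathbb E\,\mathcal W_2^2(\nu_j,\mu_j(\bar G))\le Cn\eta$ for every $j$, which proves (6).

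**Step 4: the equation.** Let $\mathcal R$ be the symmetric matrix with entries $\ell'_{ij}(L^0_{ij})$ on $\Omega$ and zero elsewhere. Its column $j$ is $\nabla\ell_j(x^j)$. The log posterior density $\mathcal H$ of $W$ satisfies
$$\nabla\mathcal H=-W+r^{-1/2}\mathcal RW+\sqrt{s/r}\,(Z+Z^\top)W,\qquad Z=S-\sqrt{sr}\,G^0 .$$
Integration by parts gives $\mathbb E[\nabla\mathcal H\,W^\top\mid\mathcal Y]=-rI$. This is justified because, by (8), all the terms are integrable under the joint law, and hence under almost every posterior. Dividing by $r$, we get the exact identity
$$\bar G-I-\frac1r\sum_j\mathbb E_{\nu_j}\big[\nabla\ell_j(x)x^\top\big]=\Xi,\qquad\Xi=\sqrt{s/r}\;\mathbb E[(Z+Z^\top)G^0\mid\mathcal Y].\tag{20}$$
Since $\mathbb E\|Z\|\le2\sqrt n$, we have $\mathbb E\|\Xi\|_*\le Cn\sqrt\eta$.

On the other hand, the mean constraint and Lemma 1(iii) show that, for every $G\succ0$,
$$\mathcal E(G)=G-I-\frac1r\sum_j\mathbb E_{\mu_j(G)}\big[\nabla\ell_j(x)x^\top\big].\tag{21}$$
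For any vectors $x,x'$,
$$\|\nabla\ell_j(x')x'^\top-\nabla\ell_j(x)x^\top\|_*\le\big(|\nabla\ell_j(x)|+\lambda|x|\big)|x-x'|+\lambda|x-x'|^2 .$$
Put
$$D(G)^2=\sum_j\mathcal W_2^2(\nu_j,\mu_j(G)),\qquad V^2=\sum_j\mathbb E_{\nu_j}\big(|\nabla\ell_j(x)|+\lambda|x|\big)^2 .$$
By (8), $\mathbb EV^2\le Cn^2$. Subtract (20) from (21), use optimal couplings, and apply Cauchy–Schwarz:
$$\|\mathcal E(G)\|_*\le\|G-\bar G\|_*+\|\Xi\|_*+\frac{V\,D(G)+\lambda D(G)^2}r.\tag{22}$$
Taking $G=\bar G$ and using $\mathbb ED(\bar G)^2\le Cn^2\eta$ proves (7). $\square$

## C Proof of Corollary 1

Let $T=(\alpha,s,S)$ and $F(t)=\mathrm I(T;Y\mid\Omega)$. Then $F(0)=0$, and
$$F(1)\le\mathrm H(\alpha)+\mathrm I(S;W\mid s)\le\mathrm H(\alpha)+\eta n^2 .$$
Write $\mathcal O_{ij}$ for the pattern and the observations outside the entry $\{i,j\}$. The information is multilinear in the sampling probabilities, so the chain rule gives
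$$F'(t)=\sum_{i<j}\pi_{ij}\,\mathrm I(T;Y_{ij}\mid\mathcal O_{ij}).$$

For a missing entry, the law of $Y_{ij}$ given $(\Omega,Y,T)$ is $P^T_{ij}=\int p_{ij}(\cdot\mid x_i)\,\nu_j(dx)$. Pinsker's inequality yields
$$\int_0^1\sum_{i<j}\pi_{ij}\,\mathbb E\big[\mathbf 1_{\{i,j\}\notin\Omega}\,\mathrm{TV}^2(P_{ij},P^T_{ij})\big]dt\le F(1)/2 .$$

By (8) and Pinsker's inequality, $x\mapsto p_{ij}(\cdot\mid x)$ is $(\sqrt\lambda/2)$-Lipschitz in total variation. An optimal coupling then gives
$$\sum_i\mathrm{TV}^2(P^T_{ij},\bar P_{ij})\le\frac\lambda4\,\mathcal W_2^2\big(\nu_j,\mu_j(\bar G)\big).$$
The constant in (6) does not depend on $(\alpha,\Omega)$. Summing over $j$ and using the triangle inequality completes the proof. $\square$

## D Proof of Theorem 3

It suffices to prove convergence along an arbitrary sequence of models satisfying H1–H3, with $a$ and $\lambda$ fixed and $n\to\infty$.

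Given $W$, the entries of $\mathcal R$ above the diagonal are independent, centered and sub-Gaussian with variance proxy $\lambda$, by (8). Each row has at most $d$ nonzero entries. For such a matrix, Corollary 3.3 of Bandeira and van Handel (2016) gives
$$\mathbb E[\|\mathcal R\|\mid W]\le C_2\sqrt\lambda\,\big(\sqrt d+\sqrt{\log n}\big),$$
with $C_2$ absolute.

Let $v$ be a unit eigenvector attaining $\|\mathcal R\|$. Resampling one entry decreases the norm by at most $2|v_iv_j|$ times the change in that entry. The Efron–Stein inequality and the sub-Gaussian maximal inequality therefore give $\operatorname{Var}(\|\mathcal R\|\mid W)\le C\log n$. Consequently,
$$\mathbb E\big(r^{-1/2}\|\mathcal R\|-C_2\sqrt{c_0}\big)_+\longrightarrow0 .$$

Put $\bar R=r^{-1/2}\,\mathbb E[\mathcal R\mid\mathcal Y]$ and $B=I-\bar R+K(\bar G)$. For small $c_0$, the last display and (10) show that the symmetric matrix $B$ has its spectrum in $[3/4,5/4]$ with probability tending to one. On this event, $G^*=B^{-1}$ belongs to $\mathcal C$.

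We have $\|R(\bar G)-\bar R\|_F^2\le\lambda^2D(\bar G)^2/r=o_P(n)$, and
$$B(\bar G-G^*)=\mathcal E(\bar G)+\big(R(\bar G)-\bar R\big)\bar G .$$
Theorem 2 thus gives $\|\bar G-G^*\|_*=o_P(n)$. The operator norms are bounded in probability, so $\|\bar G-G^*\|_F^2=o_P(n)$ as well.

On the event $\|\bar G\|\le\kappa_0+1$, Lemma 1(ii) and (F3) imply
$$D(G)\le D(\bar G)+C\sqrt n\,\|G-\bar G\|_F\qquad\text{for all }G\in\mathcal C.\tag{23}$$
Hence $D(G^*)=o_P(n)$. By (22), $\|\Psi(G^*)\|_*\le2\|\mathcal E(G^*)\|_*=o_P(n)$.

As a fixed point of (4), $\hat G$ satisfies $\langle\Psi(\hat G),G-\hat G\rangle\ge0$ for every $G\in\mathcal C$. With (5), this gives
$$\tfrac18\|G^*-\hat G\|_F^2\le\langle\Psi(G^*),G^*-\hat G\rangle\le2\|\Psi(G^*)\|_*=o_P(n).$$
Using (23) once more, $n^{-1}\|\hat G-\bar G\|_F^2+n^{-2}D(\hat G)^2$ tends to zero in probability. By (13) it is bounded in $L^2$, so it also tends to zero in expectation.

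Finally, $\hat G$ and $\mu_j(\hat G)$ depend only on $Y$. Average over $(s,S)$ given $Y$, and use the convexity of $\|\cdot\|_F^2$ and of $\mathcal W_2^2$. This proves the theorem. $\square$

## E Proof of Lemma 1

(i) The function $\log(d\mu/dq)$ is affine, and $\nu$ and $\mu$ have the same mean. Hence
$$\mathrm{KL}(\nu\|q)=\mathrm{KL}(\nu\|\mu)+\mathrm{KL}(\mu\|q).$$

(ii) Let $\omega$ and $\omega'$ be the centered laws (9) for $(b,A)$ and $(b',A')$. They and all their exponential tilts satisfy (F1) with $\Gamma=I$. Up to a constant vector, $\nabla\log(d\omega/d\omega')$ equals
$$h(\xi)=(A-A')^\top\nabla\ell(b+A\xi)+A'^\top\big(\nabla\ell(b+A\xi)-\nabla\ell(b'+A'\xi)\big).$$
Choose the tilt $\omega''$ of $\omega'$ for which $\nabla\log(d\omega/d\omega'')=h-\mathbb E_\omega h$. Since $\omega$ and $\omega'$ are both centered, the argument of (i) and (F1) give
$$\mathcal W_2^2(\omega,\omega')\le2\,\mathrm{KL}(\omega\|\omega')\le2\,\mathrm{KL}(\omega\|\omega'')\le\mathbb E_\omega|h-\mathbb E_\omega h|^2 .$$

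Put $\Delta=|b-b'|+\|A-A'\|_F$. By the Poincaré inequality, the first term of $h$ has total variance at most $\lambda^2M^2\Delta^2$. The second has second moment at most $\lambda^2M^2\Delta^2$, because $\mathbb E_\omega\xi\xi^\top\preceq I$. Thus $\mathcal W_2(\omega,\omega')\le2\lambda M\Delta$. Under an optimal coupling, $b+A\xi$ and $b'+A'\xi'$ are within $\Delta+2\lambda M^2\Delta$ in $L^2$.

(iii) Let $u=-G^{-1}x+\nabla\ell(x)+\theta$ be the gradient of the log density of $\mu$. Integration by parts gives
$$\mathbb Eu=0,\qquad\operatorname{Cov}(u,x)=-I,\qquad\operatorname{Cov}(u,\nabla\ell)=-\mathbb E\nabla^2\ell .$$
The second identity reads $\operatorname{Cov}(\nabla\ell,x)=G^{-1}\operatorname{Cov}(\mu)-I=-KG$. The third then reads $K+\operatorname{Cov}(\nabla\ell)=-\mathbb E\nabla^2\ell$, which gives the upper bound on $K$. The lower bound follows from $\operatorname{Cov}(\mu)\preceq G$.

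(iv) The first identity gives $\mathbb E\nabla\ell=G^{-1}b-\theta(b)$. Its Jacobian is $G^{-1}-\operatorname{Cov}(\mu)^{-1}\preceq0$. $\square$

## F Proof of Lemma 2

We show that the Bayes estimator of $x$ in Gaussian noise is nearly linear, and then integrate over the noise level. The rotation of two copies follows the doubling argument of Geng and Nair (2014). The Hermite estimate is of the kind used by Johnson and Barron (2004).

Let $\mathcal D_k=(\mathcal D,\zeta_1,\dots,\zeta_k)$. Fix $t\in[0,1/\eta]$, put $y=\sqrt t\,x+z$, and define
$$\hat x_k=\mathbb E[x\mid\mathcal D_k,y],\qquad\epsilon_k=\mathbb E|x-\hat x_k|^2,\qquad g_k(t)=\min_B\mathbb E|\hat x_k-By|^2 .$$
The minimum is over $\mathcal D_k$-measurable matrices, and independent randomization of $B$ cannot lower it. The sequence $\epsilon_k$ is nonincreasing and bounded by $\kappa n$. The formula for the best linear estimator gives
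$$g_k(t)=\mathbb E\operatorname{tr}\big[\Sigma_k(I+t\Sigma_k)^{-1}\big]-\epsilon_k.\tag{24}$$

Fix $k$ and write $\hat x_k=f(y)$. The function $f$ depends only on $\mathcal D_k$. It is odd, because the conditional law of $x$ is symmetric.

**Step 1: linearity given $\Sigma$.** Add independent Gaussian noise of variance $1-t\eta/2$ to $\sqrt t\,\zeta_{k+1}$. This produces $y'=\sqrt t\,x_{k+1}+z'$ with $z'$ standard Gaussian. Let $F(y,y')=\mathbb E[x\mid\mathcal D_k,y,y']$. Then
$$\mathbb E|F(y,y')-f(y)|^2\le\epsilon_k-\epsilon_{k+1}.$$

Given $(\Sigma,\mathcal D_k)$, the pairs $(x,y)$ and $(x_{k+1},y')$ are independent copies of a centered Gaussian vector. Their joint law is unchanged by an orthogonal mixing of the two copies. With $y_\pm=(y\pm y')/\sqrt2$, it follows that
$$F(y_+,y_-)=\frac{F(y,y')+F(y',y)}{\sqrt2}.$$
Replacing each of the three terms by the corresponding value of $f$ gives
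$$\mathbb E\Big|f(y_+)-\frac{f(y)+f(y')}{\sqrt2}\Big|^2\le(1+\sqrt2)^2(\epsilon_k-\epsilon_{k+1}).\tag{25}$$

Condition on $(\Sigma,\mathcal D_k)$, and expand $f=\sum_{p\text{ odd}}f_p$ in Hermite components for $\mathcal N(0,I+t\Sigma)$. The vector $y_+$ has correlation $2^{-1/2}$ with each of $y$ and $y'$. The conditional value of the left side of (25) is therefore
$$\sum_{p\text{ odd}}2\big(1-2^{(1-p)/2}\big)\|f_p\|_{L^2}^2\ \ge\ \sum_{p\ge3}\|f_p\|_{L^2}^2 .$$
The linear component is $f_1(y)=B_*y$, with $B_*=\mathbb E[f(y)y^\top\mid\Sigma,\mathcal D_k](I+t\Sigma)^{-1}$. We have shown that
$$\mathbb E|f(y)-B_*y|^2\le6(\epsilon_k-\epsilon_{k+1}).\tag{26}$$

**Step 2: removing the dependence on $\Sigma$.** We estimate $B_*$ from $m$ further samples. For $v\sim\mathcal N(0,I/2)$, define
$$J(u)=2\,\mathbb E_v[f(u+v)v^\top].$$
This function depends only on $\mathcal D_k$. By Bessel's inequality, $\|J(u)\|_F^2\le2\,\mathbb E_v|f(u+v)|^2$.

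Suppose that $u\sim\mathcal N(0,I/2+t\Sigma)$ given $(\Sigma,\mathcal D_k)$, independently of $v$. Then $u+v$ has the conditional law of $y$, and
$$\mathbb E[v\mid u+v,\Sigma,\mathcal D_k]=\tfrac12(I+t\Sigma)^{-1}(u+v).$$
Hence $\mathbb E[J(u)\mid\Sigma,\mathcal D_k]=B_*$.

Since $t\eta\le1$, adding noise to $\sqrt t\,\zeta_{k+1},\dots,\sqrt t\,\zeta_{k+m}$ produces conditionally independent copies $u_1,\dots,u_m$ of $u$. Put $\hat B=m^{-1}\sum_iJ(u_i)$. This matrix is independent of $y$ given $(\Sigma,\mathcal D_k)$, so
$$\mathbb E|(\hat B-B_*)y|^2\le\frac2m\,\mathbb E\big[(1+t\|\Sigma\|)\,|f(y)|^2\big]\le\frac{7\kappa^2n}{\eta m}.\tag{27}$$
The last step uses Cauchy–Schwarz and $\mathbb E|f(y)|^4\le\mathbb E|x|^4\le3\kappa^2n^2$.

The matrix $\hat B$ is a randomized function of $\mathcal D_{k+m}$, and $\mathbb E|\hat x_{k+m}-\hat x_k|^2=\epsilon_k-\epsilon_{k+m}$. By (26) and (27),
$$g_{k+m}(t)\le\mathbb E|\hat x_{k+m}-\hat By|^2\le21(\epsilon_k-\epsilon_{k+m})+\frac{21\kappa^2n}{\eta m}.$$
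Average over $k=0,m,\dots,(m-1)m$. The first terms telescope, and we obtain
$$\frac1m\sum_{i=1}^mg_{im}(t)\le\frac{42\kappa^2n}{\eta m}\qquad\text{for all }t\le1/\eta.\tag{28}$$

**Step 3: relative entropy.** The law of $\tilde x$ given $\mathcal D_k$ is centered, with covariance $\Sigma_k+\eta I$. Let $\Delta_k$ be its expected relative entropy with respect to $\mathcal N(0,\Sigma_k+\eta I)$. By (F2) and (24),
$$\Delta_k=\tfrac12\,\mathbb E\log\det(I+\Sigma_k/\eta)-\mathrm I(x;\tilde x\mid\mathcal D_k)=\frac12\int_0^{1/\eta}g_k(t)\,dt .$$
By (28), some $k\le m^2$ satisfies $\Delta_k\le21\kappa^2n/(\eta^2m)$.

Conditioning lowers the entropy of $\tilde x$, so $\mathrm I(x;\tilde x\mid\mathcal D_k)\le\mathrm I(x;\tilde x\mid\mathcal D)$. Therefore
$$\Delta_0\le\Delta_k+\tfrac12\,\mathbb E\big[\log\det(\eta I+\Sigma_0)-\log\det(\eta I+\Sigma_k)\big].$$
Expand the second log-determinant around $\Sigma_0$. The linear term has mean zero, since $(\Sigma_k)$ is a martingale. On positive semidefinite matrices, the Hessian is bounded in absolute value by $\eta^{-2}$. Thus
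$$\Delta_0\le\Delta_k+\frac{\mathbb E\|\Sigma_k-\Sigma_0\|_F^2}{4\eta^2}\le\frac{21\kappa^2n}{\eta^2m}+\frac{\mathbb E\|\Sigma_{m^2}-\Sigma_0\|_F^2}{4\eta^2}.\qquad\square$$
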